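\documentclass{amsart}
\usepackage{amssymb}
\title[Uniqueness of the Sadovskii Vortex]{Uniqueness of the Sadovskii Vortex: Global Solutions with Cross Singularities in an Unstable Free Boundary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\eps{\varepsilon}

\begin{document}
\begin{abstract}
We classify the solutions of
$$\Delta u=-\chi_{\{u>0\}}$$
in a half-plane which vanish on the boundary and whose positivity set is bounded and non-empty. Up to translation and scaling there is exactly one. For the Euler equations this means that Sadovskii's touching pair of vortex patches is {\em unique}. No symmetry, connectedness, regularity or variational property of the positivity set is assumed.

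We also prove that the patch is convex, that it is the only extremal of a sharp energy--impulse inequality, and that it is orbitally stable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Solutions of the unstable obstacle problem $\Delta u=-\chi_{\{u>0\}}$, studied by R. Monneau-G.S. Weiss in \cite{MW}, may have unbounded second derivatives \cite{AW}. In the plane such points are well understood. J. Andersson-H. Shahgholian-G.S. Weiss proved in \cite{ASW1} that the solution grows there like $r^2|\log r|$ and that its zero set is a right-angled cross (see \cite{ASW2} for three dimensions). These are local results. The present paper deals with the global question of how many solutions there are, for the problem
\begin{equation}\label{eq}
\begin{gathered}
\Delta u=-\chi_{\{u>0\}}\ \text{ in }\HH=\{(x,y):y>0\},\qquad u=0\ \text{ on }\partial\HH,\\
\{u>0\}\text{ is bounded and non-empty.}
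\end{gathered}
\end{equation}

Problem (\ref{eq}) is classical in fluid dynamics. The odd extension of $u$ is the stream function, in a moving frame, of two vortex patches of opposite sign which touch and travel without change of shape. This flow was found numerically by V.S. Sadovskii \cite{Sa} in 1971, and again as the limit of a family of translating vortex pairs in \cite{Pi}, \cite{ST}. Its existence has been proved only recently, by D. Huang-J. Tong \cite{HT} through a fixed point argument and by K. Choi-I.-J. Jeong-Y.-J. Sim \cite{CJS} through maximization of the kinetic energy. A scale invariant variational problem and the stability of its {\em set} of maximizers are treated in \cite{ACJSW}. For related singularities of rotating patches see \cite{WZZ} and \cite{HTZ}.

To our knowledge uniqueness has remained open, even among energy maximizers, and it has not been known whether the different constructions yield the same flow. For the two other classical travelling vortices, uniqueness is due to C.J. Amick-L.E. Fraenkel \cite{AF} (Hill's vortex) and G.R. Burton \cite{Bu} (Lamb's dipole). Both proofs lift the problem to higher dimensions, where the solution turns out to be radial. Three things make (\ref{eq}) harder:\\
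(i) The lifted equation is not rotation invariant, and no explicit solution is known.\\
(ii) There is no comparison principle, and a solution is not known in advance to have low Morse index.\\
(iii) The free boundary meets $\partial\HH$ in cross singularities, at which all solutions agree to leading order.

Our approach is to compare free boundaries which {\em cross} each other. We show that two of them which cross once cannot do so tangentially. The reason is a sign property of the Green function along the free boundary of an arbitrary solution (Theorem \ref{sign}). At the singular points the tangent is replaced by the constant term in a logarithmic expansion of the slope (Proposition \ref{corner}). Sliding one solution in from infinity then forces it to agree with the other.

\begin{theoremA}
There is a solution $u_*$ of (\ref{eq}) such that every solution of (\ref{eq}) has the form
$$u(x,y)=\lambda^2u_*\Big(\frac{x-a}{\lambda},\frac y\lambda\Big),\qquad a\in\R,\ \lambda>0.$$
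Moreover:

(i) $D_*:=\{u_*>0\}=\{|x|<1,\ 0<y<h(x)\}$, where $h\in C([-1,1])$ is even, vanishes at $\pm1$, and is analytic with $h''<0$ in $(-1,1)$.

(ii) $|h'(x)|+\frac4\pi\log h(x)$ has a finite limit as $x\to\pm1$, and
$$\frac{u_*(1+\rho x,\rho y)}{\rho^2|\log\rho|}\to-\frac{xy}{\pi}\quad\text{as }\rho\to0,$$
uniformly for $x^2+y^2\le1$, $y\ge0$.
\end{theoremA}

For a function $\omega\ge0$ on $\HH$ with Green potential $\psi_\omega$, the energy and the impulse are $E(\omega)=\int_\HH\omega\psi_\omega$ and $I(\omega)=\int_\HH y\,\omega$. Theorem A turns statements about the set of maximizers into statements about a single vortex.

\begin{theoremB}
(i) If $0\le\omega\le1$ and $0<I(\omega)<\infty$, then
$$\frac{E(\omega)}{I(\omega)^{4/3}}\le\frac{E(\chi_{D_*})}{I(\chi_{D_*})^{4/3}}.$$
Equality holds if and only if $\omega=\chi_{\lambda D_*+(a,0)}$ a.e.\ for some $\lambda>0$, $a\in\R$.

(ii) For each $\eps>0$ there is $\delta>0$ with the following property. Let $\omega(t)$ solve the Euler equations in $\R^2$ with compactly supported initial vorticity $\omega_0$, odd in $y$, such that $0\le\omega_0\le1+\delta$ in $\HH$ and $\int_\HH y\,|\omega_0-\chi_{D_*}|\le\delta$. Then
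$$\inf_{a\in\R}\int_\HH y\,|\omega(t)-\chi_{D_*+(a,0)}|\le\eps\quad\text{for all }t\in\R.$$
\end{theoremB}

\begin{remark}
1) Theorem A also covers touching pairs defined by the Euler equations alone. Let $D\subset\HH$ be bounded by a rectifiable Jordan curve which meets $\partial\HH$, and suppose that the odd extension of $\chi_D$ travels with velocity $(W,0)$. Then $u=\psi_{\chi_D}-Wy$ is constant on $\partial D$, hence zero there. Thus $W>0$, and the maximum principle gives $D=\{u>0\}$. Pairs at a positive distance from each other are not treated here.

2) Several of our tools are borrowed. The lifting goes back to \cite{Ni} and is combined with moving planes \cite{GNN} as in \cite{AF}, \cite{Bu}. Lemma \ref{end} follows the idea of \cite{ASW1} to split off a harmonic quadratic polynomial at each scale. For sliding see \cite{BN}, and for intersection comparison in a free boundary problem see \cite{SW}. The passage from Theorem A to Theorem B is the usual concentration-compactness argument (cf. \cite{BLL}, \cite{ACJSW}).
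\end{remark}

Theorem A is proved in Corollary \ref{unique}, apart from existence. Theorem B and existence are proved at the end of Section \ref{concl}.

\section{Notation}
Points of $\overline\HH$ are written $z=(x,y)$ and $\zeta=(\xi,\eta)$, and $B_\rho$ is the ball of radius $\rho$ about the origin. Translations are always horizontal. A solution of (\ref{eq}) is continuous in $\overline\HH$ and satisfies the equation in the sense of distributions. With $t=x-\xi$, the Green function of $\HH$ is
\begin{equation}\label{g}
g(t,y,\eta)=\frac1{4\pi}\log\frac{t^2+(y+\eta)^2}{t^2+(y-\eta)^2}=\frac1{2\pi}\int_{|y-\eta|}^{y+\eta}\frac{s\,ds}{t^2+s^2}.
\end{equation}
We put $G=g/y$, extended by continuity to $y=0$, and also write $G(z,\zeta)$ for $G(x-\xi,y,\eta)$. Let
$$U_\omega(z)=\frac{\psi_\omega(z)}y=\int_\HH G(z,\zeta)\,\omega(\zeta)\,d\zeta,\qquad U_D=U_{\chi_D}.$$
Then $U_{\lambda D}(\lambda z)=\lambda U_D(z)$. When $D$ is fixed we write
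$$U=U_D,\qquad p=-\partial_xU,\qquad q=-\partial_yU,\qquad\Gamma=\HH\cap\partial D.$$
Constants $c,C>0$ may depend on $D$.

\section{Preliminaries}
We quote two results. The first is used only for Theorem A (i), and the second only for Theorem B (ii).

\begin{theorem}[Analyticity, \cite{KNS}, \cite{MW}]\label{analytic}
If $\Delta u=-\chi_{\{u>0\}}$ in an open subset of $\R^2$, then $\{u=0\}$ is an analytic curve near each of its points at which $\nabla u\ne0$.
\end{theorem}

\begin{theorem}[Yudovich, see \cite{MB}]\label{yud}
For bounded, compactly supported initial vorticity which is odd in $y$, the planar Euler equations have a unique global solution with bounded, compactly supported vorticity. The vorticity is transported by an area preserving flow which leaves $\HH$ invariant, and $E$ and $I$ are conserved.
\end{theorem}

\begin{definition}
A {\em patch} is a bounded non-empty open set $D\subset\HH$ such that $D=\HH\cap\{U_D>W\}$ for some $W>0$.
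\end{definition}

Translates and dilates of patches are patches. Since $U_D=W$ on $\Gamma$, the patch determines $W$.

\begin{lemma}\label{reduce}
The solutions of (\ref{eq}) are exactly the functions $u=y\,(U_D-W)$, where $D$ is a patch.
\end{lemma}
\begin{proof}
These functions are solutions. Conversely, let $u$ be a solution and $D=\{u>0\}$. The harmonic function $\psi_{\chi_D}-u$ vanishes on $\partial\HH$ and is positive in $\HH\setminus D$, hence in $\HH$. It therefore equals $Wy$ with $W>0$.
\end{proof}

\section{A Newtonian potential in four dimensions}
Let $Q=t^2+y^2+\eta^2-2y\eta\mu$. Integration in $\mu$ shows that
\begin{equation}\label{G}
\begin{gathered}
G=\frac\eta{2\pi}\int_{-1}^1\frac{d\mu}Q,\qquad \partial_tG=-\frac\eta\pi\int_{-1}^1\frac{t\,d\mu}{Q^2},\\
\kappa:=-\partial_yG=\frac\eta\pi\int_{-1}^1\frac{y-\eta\mu}{Q^2}\,d\mu.
\end{gathered}
\end{equation}
Write $Z=(x,Y)\in\R\times\R^3$, and let $\Phi(Z)=1/(4\pi^2|Z|^2)$ be the fundamental solution in $\R^4$. The first formula says that
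$$U_\omega(x,|Y|)=(\Phi*f)(Z),\qquad f(Z)=\frac{\omega(x,|Y|)}{|Y|},\qquad\int_{\R^4}f=4\pi I(\omega).$$
Let $0\le\omega\le1$. By H\"older's inequality with exponents $5/3$ and $5/2$, we have $(\Phi\chi_{B_\eps})*f\le C\eps$. Hence there is $\Phi_\eps\in C_c(\R^4)$, independent of $\omega$, such that
\begin{equation}\label{approx}
|\Phi*f-\Phi_\eps*f|\le C\eps\,(1+I(\omega)),
\end{equation}
with an absolute constant $C$. If $I(\omega)<\infty$, it follows that $U_\omega$ is continuous in $\overline\HH$, tends to zero at infinity, and is bounded in terms of $I(\omega)$. By elliptic regularity it is $C^1$ in $\HH$.

\begin{lemma}\label{vertical}
For every patch, $q>0$ in $\HH$. Consequently $D=\{0<y<h(x)\}$ with a continuous, compactly supported $h\ge0$. We have $h(x)>0$ if and only if $U(x,0)>W$. On this set $h$ is $C^1$ and $h'=-p/q$, evaluated on $\Gamma$.
\end{lemma}
\begin{proof}
Regard $U$ as a function on $\R^4$, and let $\mathcal D=\{U>W\}$. Let $Z^\lambda$ be the reflection of $Z$ in $\{Y_1=\lambda\}$. Call $\lambda>0$ admissible if $Z^\lambda\in\mathcal D$ whenever $Z\in\mathcal D$ and $Y_1>\lambda$. Large values are admissible.

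If $\lambda$ is admissible, then $f(Z^\lambda)\ge f(Z)$ a.e.\ in $\{Y_1>\lambda\}$. Equality cannot hold a.e., because $f$ has compact support and is even in $Y_1$. Thus $U(Z^\lambda)-U(Z)$ is a positive Green potential in $\{Y_1>\lambda\}$. By Hopf's lemma,
$$\frac{U(Z^\lambda)-U(Z)}{Y_1-\lambda}$$
is positive up to $Y_1=\lambda$. This quotient is continuous in $(Z,\lambda)$ for $Y_1\ge\lambda>0$, and its non-negativity on $\mathcal D$ implies admissibility. As $\mathcal D$ is bounded, the admissible values form an open and closed subset of $(0,\infty)$. So all $\lambda>0$ are admissible, which gives $q>0$. The remaining statements follow from the continuity of $U$ and the implicit function theorem.
\end{proof}

We shall cut $D$ into horizontal segments. Their contributions to $q$ are expressed by
$$T(t,\eta)=\int_t^\infty\kappa(t',1,\eta)\,dt',\qquad\eta\ne1.$$

\begin{lemma}\label{slices}
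(i) If $\eta<1$, then $\kappa(\cdot,1,\eta)>0$ and $T(0,\eta)=\eta/2$. If $\eta>1$, then $T$ is odd in $t$. In both cases
$$0\le T(t,\eta)\le\frac{2\eta}{3\pi t^3}\ \text{ for }t>0,\qquad|\kappa(\cdot,1,\eta)|\le\frac C{|\eta-1|(1+\eta)^2}.$$
(ii) $\int_1^\infty\sup_tT(t,\eta)\,d\eta\le\frac{\log2}{2\pi}$.\\
(iii) If $\eta>1$, $0<t_1\le t_2$ and $t_1t_2\ge\eta^2-1$, then $T(t_1,\eta)\ge T(t_2,\eta)$.
\end{lemma}
\begin{proof}
(i) For $\eta<1$, formula (\ref{G}) gives $0<\kappa\le2\eta/(\pi t^4)$. The value of $T(0,\eta)$ comes from $\int_\R g\,dt=\min(y,\eta)$. For $\eta>1$, harmonicity of $g$ gives $\kappa(t,1,\eta)=\int_0^1s\,\partial_t^2g(t,s,\eta)\,ds$, so that
\begin{equation}\label{T}
T(t,\eta)=\frac{2\eta}\pi\int_0^1\frac{s^2\,t\,ds}{(t^2+(\eta-s)^2)(t^2+(\eta+s)^2)}.
\end{equation}
This proves the claims on $T$, and by differentiation the bound on $\kappa$ for $\eta\ge2$. For $\eta<2$ the bound follows from $\kappa=g-\partial_yg$, valid at $y=1$.

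(ii) By (\ref{T}),
$$T\le\frac1\pi\int_0^1\frac{\eta\,s^2\,ds}{(\eta-s)(\eta+s)^2}=\frac1{2\pi}\int_0^1\Big(\frac{s^2}{\eta^2-s^2}+\frac{s^2}{(\eta+s)^2}\Big)ds.$$
The integral of the right-hand side over $\eta>1$ is
$$\frac1{2\pi}\int_0^1\Big(s\operatorname{artanh}s+\frac{s^2}{1+s}\Big)ds=\frac{\log2}{2\pi}.$$

(iii) Let $y=1$, $a=\sqrt{\eta^2-1}$ and $A=t^2+1+\eta^2$. We have
$$g=\frac1{2\pi}\operatorname{artanh}\frac{2\eta}A\ge\frac\eta{\pi A},\qquad\partial_yg=\frac{\eta\,(A-2)}{\pi(A^2-4\eta^2)}.$$
So $\kappa\ge0$ when $A\ge2\eta^2$, which means that $T$ is non-increasing for $t\ge a$. It remains to show that $T(t,\eta)\ge T(a^2/t,\eta)$ for $0<t\le a$. Differentiation confirms that
$$T(t,\eta)=\frac\eta{2\pi}\arctan\frac{2t}{t^2+a^2}-t\,g(t,1,\eta).$$
The first term is invariant under $t\mapsto a^2/t$. For the second, substitute $t=ae^v$ and $s=ae^w$ in (\ref{g}). With $e^{w_0}=(\eta+1)/a$ we obtain
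$$t\,g=\frac a{4\pi}\int_{-w_0}^{w_0}\frac{e^w\,dw}{\cosh(w-v)}.$$
For $v\ge0$, the value at $v$ exceeds the value at $-v$ by
$$\frac a{2\pi}\int_0^{w_0}\Big(\frac{\sinh w}{\cosh(w-v)}-\frac{\sinh w}{\cosh(w+v)}\Big)dw\ge0.\qedhere$$
\end{proof}

We also record that for $r\ge1$,
\begin{equation}\label{J}
J(r):=\int_0^rg(0,1,\eta)\,d\eta=\frac1{2\pi}\int_{r-1}^{r+1}(1+\log s)\,ds\le\frac{1+\log r}\pi.
\end{equation}
The difference between the two sides of the inequality tends to zero as $r\to\infty$.

\section{Growth of the Solution at the Contact Points}
The function $U$ fails to be $C^1$ at the ends of the patch, so moving planes in $x$ cannot be started in the usual way. The following lemma provides the starting position.

\begin{lemma}\label{end}
Let $D$ be a patch, translated so that $\max\operatorname{supp}h=0$, and let
$$\Lambda(\rho)=\frac2\pi\int_{D\setminus B_{2\rho}}\frac{|\xi|\,\eta}{|\zeta|^4}\,d\zeta.$$
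(i) $|U(\rho z)-W+\rho\Lambda(\rho)x|\le C\rho$ for $z\in\overline\HH$, $|z|\le1$.\\
(ii) $\Lambda(\rho)\to\infty$ as $\rho\to0$.\\
(iii) As $z\to0$ on $\Gamma$, we have $y/|z|\to1$ and $p(z)=\Lambda(|z|)+O(1)$. Moreover $h>0$ and $h'<0$ on some interval $(-\eps,0)$.
\end{lemma}
\begin{proof}
By Lemma \ref{vertical}, $U(0)=W$. Since $\partial_xG(0,\zeta)=2\xi\eta/(\pi|\zeta|^4)$,
$$\frac{U(\rho z)-W}\rho+\Lambda(\rho)x=\int_{D/\rho}\Big(G(z,\zeta)-G(0,\zeta)-x\,\partial_xG(0,\zeta)\chi_{\{|\zeta|\ge2\}}\Big)d\zeta.$$
As $\partial_yG(0,\zeta)=0$, the integrand is $O(|\zeta|^{-3})$ for $|\zeta|\ge2$. Its $L^1$-norm on $B_2\cap\HH$ is bounded by (\ref{approx}). This proves (i).

Suppose that the monotone function $\Lambda$ has a finite limit $\Lambda_0$, which is necessarily positive. Then $\chi_{D/\rho}\to0$ locally in measure, and the last integral tends to zero for each $z$. Thus $(U(\rho z)-W)/\rho\to-\Lambda_0x$. Every $z\in B_1\cap\HH$ with $x<0$ then belongs to $D/\rho$ for all small $\rho$. This contradiction proves (ii).

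By (i) and (ii), $U(x,0)>W$ for small $x<0$, and $x/|z|\to0$ as $z\to0$ on $\Gamma$. For $|z|=1$ and $y\ge1/2$, the $x$-derivative of the integrand above is bounded in $L^1(\HH)$ as well. This gives $p=\Lambda+O(1)$, and so $h'=-p/q<0$ near $0$.
\end{proof}

\begin{corollary}\label{symm}
After a translation, every patch is symmetric in $x$, and $p>0$ for $x,y>0$.
\end{corollary}
\begin{proof}
Let $b=\max\operatorname{supp}h$. Call $\lambda$ admissible if $h(2\lambda-x)\ge h(x)$ for all $x>\lambda$. Let $[\lambda_*,\infty)$ be the largest half-line of admissible values. By Lemma \ref{end} (iii), $\lambda_*<b$. The function $h$ is non-increasing, hence positive, on $[\lambda_*,b)$.

The kernel $G$ is strictly decreasing in $|t|$. Therefore, if $\lambda$ is admissible and $D$ is not symmetric about $\{x=\lambda\}$, then
$$U(2\lambda-x,y)>U(x,y)\quad(x>\lambda,\ y\ge0),\qquad p(\lambda,y)>0\quad(y>0).$$
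For $\lambda=\lambda_*$ this would give $h(2\lambda_*-x)>h(x)$ on $(\lambda_*,b]$ and $h'(\lambda_*)<0$. All values near $\lambda_*$ would then be admissible. So $D$ is symmetric about $\{x=\lambda_*\}$, and the displayed inequalities hold for every $\lambda>\lambda_*$.
\end{proof}

We call such a patch {\em centered}. It has the form
$$D=\{|x|<b,\ 0<y<h(x)\}=\{0<y<H,\ |x|<X(y)\},$$
where $X$ is the inverse of $h|_{[0,b]}$. Integration over the horizontal segments gives
\begin{align}
p(x,y)&=\int_0^H\big(G(x-X(\eta),y,\eta)-G(x+X(\eta),y,\eta)\big)\,d\eta,\label{p}\\
q(x,y)&=\int_0^{H/y}\Big(T\Big(\frac{x-X(ys)}y,s\Big)-T\Big(\frac{x+X(ys)}y,s\Big)\Big)ds.\label{q}
\end{align}
For $x\ge0$, Lemma \ref{slices} bounds the integrand in (\ref{q}) by $s$ if $s<1$, and by $\sup_tT(t,s)$ if $s>1$. Hence
\begin{equation}\label{qupper}
0<q\le\frac12+\frac{\log2}{2\pi}<0.611\quad\text{in }\HH.
\end{equation}

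Next we find a quantity which distinguishes two patches at a common endpoint.

\begin{proposition}\label{corner}
For every patch the limit
$$e(D)=\lim\Big(|h'(x)|+\frac4\pi\log h(x)\Big)$$
at the endpoints of $\operatorname{supp}h$ exists and is finite. We have $e(\lambda D)=e(D)+\frac4\pi\log\lambda$. If $A\subsetneq B$ are patches with a common endpoint, then $e(A)<e(B)$. Finally, $\Lambda(\rho)=\frac1\pi|\log\rho|+O(1)$ in Lemma \ref{end}.
\end{proposition}
\begin{proof}
Let $D$ be centered. We evaluate $p$ and $q$ at $(X(y),y)$ and let $y\to0$. By Lemma \ref{end} and (\ref{qupper}), $|X'(y)|=q/p\to0$. Thus
$$\beta(y,\eta)=\frac{X(y)-X(\eta)}{\eta-y}>0$$
is bounded for small $y$ and all $\eta\in(0,H)$. The first kernel in (\ref{p}) is then at least $c/\eta$ for $\eta\ge2y$, while the second is bounded. So $p\ge c|\log y|$ and $|X'(y)|\le C/|\log y|$, which implies
\begin{equation}\label{beta}
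\beta(y,\eta)\le\frac C{1+|\log\max(y,\eta)|}.
\end{equation}

{\em Expansion of $p$.} By (\ref{g}),
$$0\le G(0,y,\eta)-G(X(y)-X(\eta),y,\eta)\le\beta(y,\eta)^2\,G(0,y,\eta).$$
By (\ref{beta}), the integral of the right-hand side over $\eta<2y$ tends to zero. For $\eta\ge2y$ it is at most $C\eta^{-1}(1+|\log\eta|)^{-2}$, which is integrable. Moreover $\int_0^HG(0,y,\eta)\,d\eta=J(H/y)$. Dominated convergence in (\ref{p}), together with (\ref{J}), now gives
\begin{equation}\label{pexp}
p=\frac1\pi\big(1+|\log y|\big)+m(D)+o(1),
\end{equation}
where
\begin{align*}
m(D)&=\frac{\log H}\pi-\frac1\pi\int_0^H\Big(\frac1\eta-\frac\eta{(b-X)^2+\eta^2}+\frac\eta{(b+X)^2+\eta^2}\Big)d\eta\\
&=\lim_{r\to0}\Big(\frac{\log r}\pi+\frac2\pi\int_{D\cap\{\eta>r\}}\frac{(b-\xi)\,\eta}{((b-\xi)^2+\eta^2)^2}\,d\zeta\Big).
\end{align*}

{\em Expansion of $q$.} By Lemma \ref{slices} (i), the second term in (\ref{q}) contributes $O(y)$, and $\int_0^\infty T(0,s)\,ds=1/4$. Hence
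$$q=\frac14-\int_0^{H/y}\int_0^{(s-1)\beta(y,ys)}\kappa(t,1,s)\,dt\,ds+O(y).$$
Considering $s\le y^{-1/2}$ and $s>y^{-1/2}$ separately in (\ref{beta}), we find $\beta(y,ys)\le C\sqrt{1+s}/|\log y|$. The inner integral is therefore bounded in absolute value by $C(1+s)^{-3/2}/|\log y|$. In particular $q\to1/4$. With (\ref{pexp}) this yields $|X'(y)|\,|\log y|\to\pi/4$, and so $\beta(y,ys)|\log y|\to\pi/4$ for each $s$. By dominated convergence,
$$q=\frac14+\frac{\pi c_0+o(1)}{4|\log y|},\qquad c_0=\int_0^\infty(1-s)\,\kappa(0,1,s)\,ds.$$

Dividing the two expansions, we arrive at
$$|h'|=\frac pq=\frac4\pi|\log y|+\frac4\pi+4m(D)-c_0+o(1).$$
Thus $e(D)$ exists and differs from $4m(D)$ by an absolute constant. The second formula for $m(D)$ shows that it is strictly monotone under inclusion when the right endpoint is fixed. Left endpoints are treated by reflection. The scaling law follows from the definition of $e$. The last statement follows from (\ref{pexp}) and Lemma \ref{end} (iii).
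\end{proof}

\section{Controlling the sign of the tangential derivative of $G$}
Let $D$ be a centered patch, let $z_0=(x_0,y_0)\in\Gamma$ with $x_0\ge0$, and let $\ell=-h'(x_0)\ge0$. By (\ref{G}), the derivative of $G(\cdot,\zeta)$ at $z_0$ in the tangential direction $(1,-\ell)$ is
\begin{equation}\label{K}
K(\zeta)=\frac\eta\pi\int_{-1}^1\frac{\xi-x_0+\ell\,(y_0-\eta\mu)}{Q^2}\,d\mu.
\end{equation}
The following theorem is the main step of the paper.

\begin{theorem}\label{sign}
(i) $K(\zeta)>0$ if $\xi>x_0$ and $0<\eta\le y_0$.\\
(ii) $K(\zeta)<0$ if $\xi<x_0$ and $\zeta\in\HH\setminus D$.
\end{theorem}

Part (i) is immediate from (\ref{K}), and so is (ii) when $\ell=0$. In general (ii) depends on the equation: it fails for sets with a long flat top and a steep side. We shall show that a point violating (ii) forces a lower bound on $\ell$, while the equation imposes a smaller upper bound. First we prove that $|z|$ is monotone along the right half of $\Gamma$.

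\begin{lemma}\label{radial}
The function $n(x)=x+h(x)h'(x)$ is non-negative on $[0,b)$.
\end{lemma}
\begin{proof}
The operators $\partial_{Y_1}$ and $Y_1\partial_x-x\partial_{Y_1}$ commute with convolution by $\Phi$. Applied to $f=\chi_D(x,|Y|)/|Y|$, each gives a finite measure with a volume part and a surface part. Evaluating the convolutions at $(x,y,0,0)$, we get
\begin{align*}
q&=\int_DN\,d\zeta+\int_{-b}^bN\,h(\xi)\,d\xi,\\
xq-yp&=\int_DN\,\xi\,d\zeta+\int_{-b}^bN\,n(\xi)h(\xi)\,d\xi.
\end{align*}
Here $N=\frac1{2\pi}\int_{-1}^1\mu\,Q^{-1}d\mu$, and $\eta=h(\xi)$ in the line integrals. Both sides are continuous in $\HH$, so the identities hold on $\Gamma$, where $xq-yp=nq$. Pairing $\mu$ with $-\mu$ shows that $N$ is positive and decreasing in $|t|$.

The function $n$ is odd, and $n(x)\to b$ as $x\to b$ by Proposition \ref{corner}. If the lemma fails, then $n$ attains a negative minimum over $[0,b)$ at some $x>0$. Put $\tilde N=N(x-\xi,h(x),\eta)-N(x+\xi,h(x),\eta)$, so that $0<\tilde N<N$ for $\xi>0$. At $(x,h(x))$ we obtain
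$$n(x)\,q=\int_{D\cap\{\xi>0\}}\tilde N\xi\,d\zeta+\int_0^b\tilde Nnh\,d\xi>n(x)\int_0^b\tilde Nh\,d\xi\ge n(x)\,q,$$
a contradiction.
\end{proof}

For the rest of this section we assume $x_0>0$ and scale so that $y_0=1$. Lemma \ref{radial} then gives
\begin{equation}\label{lx}
\ell\le x_0.
\end{equation}

\begin{lemma}\label{upper}
(i) $q(z_0)\ge\frac14-\frac1{24\pi x_0^3}$.\\
(ii) If $0<d<x_0$, $r>1$ and $(x_0-d,r)\notin D$, then
$$p(z_0)\le\frac{1+\log r}\pi+0.611\,(r-1)\Big(\frac1d+\frac1{x_0}\Big).$$
\end{lemma}
\begin{proof}
(i) We use (\ref{q}). For $s<1$ we have $X(s)>x_0$, so by Lemma \ref{slices} (i) the integrand is at least
$$T(0,s)-T(2x_0,s)\ge\frac s2-\frac s{12\pi x_0^3}.$$
For $s>1$, Lemma \ref{radial} gives $X(s)^2+s^2\le x_0^2+1$, that is, $(x_0-X)(x_0+X)\ge s^2-1$. The integrand is then non-negative by Lemma \ref{slices} (iii).

(ii) By (\ref{p}) and (\ref{g}), $p(x,1)=\int_0^H\varphi(x,\eta)\,d\eta$, where for $x>0$
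$$0\le\varphi(x,\eta)=\frac2\pi\int_{|\eta-1|}^{\eta+1}\frac{xXs\,ds}{((x-X)^2+s^2)((x+X)^2+s^2)}\le g(0,1,\eta).$$
The heights $\eta\le r$ contribute at most $J(r)$ to $p(z_0)$. Let $p_2$ be the contribution of the heights $\eta>r$. For these, $X(\eta)\le x_0-d$, so $\varphi(x,\eta)/x$ is decreasing for $x\ge x_0-d$. Hence $p(x,1)\ge p_2\,x/x_0$ on $[x_0-d,x_0]$. Since $U(z_0)=W\ge U(x_0-d,r)$, we infer from (\ref{qupper}) that
$$p_2\,d\Big(1-\frac d{2x_0}\Big)\le U(x_0-d,1)-U(z_0)\le\int_1^rq(x_0-d,y)\,dy\le0.611\,(r-1).$$
Now use (\ref{J}) and $(1-\frac d{2x_0})^{-1}\le1+\frac d{x_0}$.
\end{proof}

\begin{lemma}\label{lower}
Suppose that $d>0$, $r>1$ and $K(x_0-d,r)\ge0$. Then there is a number $L$ with $d\le L\le\ell$ and $L\ge r+\sqrt{r^2-1}$ such that
$$\ell\ge\frac7{10}L+\frac54\Big(\frac1L+\frac{r^2-1}d\Big).$$
\end{lemma}
\begin{proof}
Define $\theta\in(0,1)$ by $d^2+1+r^2=r(\theta+1/\theta)$, so that $Q=r(\theta+1/\theta-2\mu)$. By (\ref{K}), the assumption reads $\ell\,(1-r\bar\mu)\ge d$, where
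\begin{align*}
\bar\mu=\frac{\int_{-1}^1\mu\,Q^{-2}d\mu}{\int_{-1}^1Q^{-2}d\mu}&=\frac{1+\theta^2}{2\theta}-\frac{(1-\theta^2)^2}{4\theta^2}\log\frac{1+\theta}{1-\theta}\\
&=\frac43\theta-\sum_{j=1}^\infty\frac{4\,\theta^{2j+1}}{(2j-1)(2j+1)(2j+3)}\ge\frac43\theta-\frac13\theta^3.
\end{align*}
In the last step we used that the coefficients of the series add up to $1/3$.

Let $k=r\theta$. Then $d^2=(1-k)(r^2/k-1)$, and since $r^2/k=r/\theta>1$ we have $k<1$. As $\theta\le k$,
$$1-r\bar\mu\le1-\frac43k+\frac13k^3=\frac13(1-k)(3-k-k^2).$$
Setting $L=d/(1-k)\ge d$, we obtain $\ell\ge3L/(3-k-k^2)\ge L$. From $k^3\ge k^2-k/4$ it follows that
\begin{align*}
3-\Big(\frac7{10}+\frac54k\Big)(3-k-k^2)&=0.9-3.05k+1.95k^2+1.25k^3\\
&\ge0.9-3.3625k+3.2k^2>0,
\end{align*}
the discriminant being negative. Hence $\ell\ge\frac7{10}L+\frac54kL$.

The formula for $d^2$ gives $kL=\frac1L+\frac{r^2-1}d$, which proves the displayed inequality of the lemma. It also shows that $L-\frac1L=d+\frac{r^2-1}d\ge2\sqrt{r^2-1}$, that is, $L\ge r+\sqrt{r^2-1}$.
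\end{proof}

\begin{proof}[Proof of Theorem \ref{sign} (ii)]
Suppose that $\zeta=(x_0-d,r)\in\HH\setminus D$, $d>0$ and $K(\zeta)\ge0$. Since $\int\mu\,Q^{-2}d\mu>0$, formulas (\ref{K}) and (\ref{lx}) give $d<\ell\le x_0$. Thus $r\ge h(x_0-d)>1$, and both preceding lemmas apply.

By Lemma \ref{lower}, $x_0\ge\ell\ge\frac7{10}L+\frac5{4L}>1.8$. So $q(z_0)>0.247$ by Lemma \ref{upper} (i). Since $\ell=p(z_0)/q(z_0)$ and $x_0\ge L$, Lemma \ref{upper} (ii) yields
$$\ell\le1.3\,(1+\log r)+\frac52(r-1)\Big(\frac1d+\frac1L\Big).$$
We compare this with Lemma \ref{lower}. The terms containing $d$ combine to $\frac{5(r-1)^2}{4d}\ge\frac{5(r-1)^2}{4L}$, and we are left with
\begin{equation}\label{final}
\frac7{10}L+\frac{5(2-r)^2}{4L}\le1.3\,(1+\log r).
\end{equation}
Let $s=\sqrt{r^2-1}$, and recall that $L\ge r+s$. We have
$$\log r\le\frac{r-1}{\sqrt r}\le(\sqrt2-1)\,s,$$
the second inequality being equivalent to $(r-1-\sqrt2)^2\ge0$. So the right-hand side of (\ref{final}) is less than $1.3+0.54s$.

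If $r\ge2$, the left-hand side is at least $1.4+0.7s$. If $r<2$, then $r-1\le0.6s$ and $\frac1{10}L+\frac{5(2-r)^2}{4L}\ge0.7(2-r)$. The left-hand side is then at least
$$0.6(r+s)+0.7(2-r)=1.3+0.6s-0.1(r-1)\ge1.3+0.54s.$$
In both cases (\ref{final}) is violated.
\end{proof}

\section{Conclusion}\label{concl}
\begin{lemma}\label{cross}
Let $A$ and $B$ be patches, not necessarily centered. Suppose that $h_A\le h_B$ on $(-\infty,x_0]$, that $h_A\ge h_B$ on $[x_0,\infty)$, and that $h_A(x_0)>0$. If $h_A'(x_0)=h_B'(x_0)$, then $A=B$.
\end{lemma}
\begin{proof}
Reflecting in $x$ and exchanging $A$ and $B$ if necessary, we may assume that the common slope is $-\ell\le0$. Then $z_0=(x_0,h_A(x_0))$ lies on the right half of both free boundaries. Theorem \ref{sign} applies to both patches, with the same kernel $K$.

To the left of $x_0$, the two patches differ by a part of $B\setminus A$, on which $K<0$. To the right they differ by a part of $A\setminus B$ lying below the height of $z_0$, on which $K>0$. As $U_A$ and $U_B$ are constant on the respective free boundaries,
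$$0=(\partial_x-\ell\partial_y)(U_A-U_B)(z_0)=\int_\HH K\,(\chi_A-\chi_B)=\int_{A\triangle B}|K|.$$
Hence $h_A=h_B$.
\end{proof}

Now let $D_1$ and $D_2$ be centered patches with $b=1$, bounded by the graphs of $h_1$ and $h_2$. Since $z\cdot\nabla U_{D_2}<0$ in $\HH$, each $z\in\HH$ lies on $\lambda\Gamma_2$ for exactly one $\lambda=\gamma(z)$. The function $\gamma$ is homogeneous of degree one, $C^1$ in $\HH$ and continuous in $\overline\HH$. It satisfies $\partial_y\gamma>0$ and $\gamma(x,0)=|x|$.

\begin{theorem}\label{slide}
For every $t>0$, the function $F_t(x)=\gamma(x+t,h_1(x))$ is increasing on $[-1,1]$.
\end{theorem}
\begin{proof}
Let $\xi=(x+t)/F_t(x)$, so that $h_2(\xi)=h_1(x)/F_t(x)$. For $|x|<1$, the derivative $F_t'(x)$ has the sign of
$$P(x,t)=h_1'(x)-h_2'(\xi).$$
By Proposition \ref{corner}, the functions $e_i=|h_i'|+\frac4\pi\log h_i$ are continuous on $[-1,1]$, with $e_i(\pm1)=e(D_i)$. Put
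$$R(x,t)=|h_2'(\xi)|-|h_1'(x)|=\frac4\pi\log F_t(x)+e_2(\xi)-e_1(x).$$
Then
$$P=R\ \text{ for }x\ge0,\qquad P>0\ \text{ for }-t\le x\le0,\qquad P=-R\ \text{ for }x\le-t.$$
Since $F_t(x)\ge t$ for $x\ge0$, we have $P(\cdot,t)>0$ on $(-1,1)$ for all large $t$.

Suppose that this positivity fails for some $t>0$, and let $t_*$ be the supremum of such $t$. Then $P(\cdot,t_*)\ge0$, so $F_{t_*}$ is non-decreasing. Moreover there are $t_j\to t_*$ and $x_j\to x_*\in[-1,1]$ with $P(x_j,t_j)\le0$. Set
$$\lambda=F_{t_*}(x_*),\qquad A=D_1+(t_*,0),\qquad B=\lambda D_2.$$
Note that $\lambda\le F_{t_*}(1)=1+t_*$, and that $A\ne B$ because $A$ is not centered.

{\em Case 1: $|x_*|<1$.} By the monotonicity of $F_{t_*}$, we have $h_A\le h_B$ to the left of $x_*+t_*$ and $h_A\ge h_B$ to the right of it. The slopes agree at this point, since $P(x_*,t_*)=0$. This contradicts Lemma \ref{cross}.

{\em Case 2: $x_*=1$.} Then $\lambda=1+t_*$ and $F_{t_*}\le\lambda$. So $A\subsetneq B$, with a common right endpoint. But $R(x_j,t_j)\le0$ gives in the limit
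$$e(B)=\frac4\pi\log\lambda+e(D_2)\le e(D_1)=e(A),$$
contradicting Proposition \ref{corner}.

{\em Case 3: $x_*=-1$.} For large $j$ we have $x_j<-t_j$ and $R(x_j,t_j)\ge0$. Hence $t_*\le1$, and $F_{t_j}(x_j)$ is bounded away from zero. Therefore $\lambda=1-t_*>0$ and $F_{t_*}\ge\lambda$. So $B\subsetneq A$, with a common left endpoint. Passing to the limit in $R$ gives $e(B)\ge e(A)$, again contradicting Proposition \ref{corner}.
\end{proof}

\begin{corollary}\label{unique}
Any two patches agree up to translation and scaling. If $D$ is a centered patch with $b=1$, then $u_*=y\,(U_D-W)$ has properties (i) and (ii) of Theorem A.
\end{corollary}
\begin{proof}
By Corollary \ref{symm} it suffices to consider $D_1$ and $D_2$ as above. Letting $t\to0$ in Theorem \ref{slide}, we see that $F_0$ is non-decreasing. It is also even, and $F_0(1)=1$. So $F_0\equiv1$, which means that $D_1=D_2$.

Property (ii) follows from Proposition \ref{corner} and Lemma \ref{end} (i). Since $\partial_yu_*=-yq<0$ on $\Gamma$, Theorem \ref{analytic} shows that $h$ is analytic. It remains to prove that $h''<0$.

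Apply Theorem \ref{slide} with $D_1=D_2=D$. The functions $(F_t-1)/t$ are increasing, so their limit as $t\to0$,
$$\sigma(x)=\partial_x\gamma(x,h(x))=\frac{-h'}{h-xh'},$$
is non-decreasing. As $\sigma'=-hh''/(h-xh')^2$, we have to show that $\sigma'(x_0)>0$ for $x_0\in[0,1)$. Differentiating $U_D$ with respect to translations and dilations of $D$ gives
$$p=\int_{-1}^1G\cdot(-h')\,d\xi,\qquad U+xp+yq=\int_{-1}^1G\cdot(h-\xi h')\,d\xi,$$
where $\eta=h(\xi)$. Let $\sigma_0=\sigma(x_0)$. At the point $(x,h(x))$ it follows that
$$q\,(h-xh')\,(\sigma-\sigma_0)-\sigma_0W=\int_{-1}^1G\cdot(\sigma(\xi)-\sigma_0)(h-\xi h')\,d\xi.$$
The kernel has a logarithmic singularity, and the density is smooth near $x_0$ and vanishes there. So we may differentiate under the integral at $x=x_0$:
$$q(z_0)\,\big(h(x_0)-x_0h'(x_0)\big)\,\sigma'(x_0)=\int_{-1}^1K\cdot(\sigma(\xi)-\sigma_0)(h-\xi h')\,d\xi.$$
By Theorem \ref{sign}, $K$ has the sign of $\xi-x_0$ on $\Gamma$. As $\sigma$ is non-decreasing and not constant, the integral is positive.
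\end{proof}

\begin{proof}[Proof of Theorem B and of existence]
Let $S$ be the supremum of $E/I^{4/3}$ over the functions in Theorem B (i). The quotient is scale invariant, so $0<S<\infty$ by (\ref{approx}). Consider a sequence with
\begin{equation}\label{maxseq}
0\le\omega_j\le1,\qquad I(\omega_j)\to1,\qquad E(\omega_j)\to S.
\end{equation}
We claim that, after translations and along a subsequence, $\int y\,|\omega_j-\chi_D|\to0$ for a patch $D$ with $I(\chi_D)=1$ and $E(\chi_D)=S$.

Since $E(\omega_j)\le I(\omega_j)\sup U_{\omega_j}$, estimate (\ref{approx}) provides $\eps>0$ and points $Z_j$ with $(\Phi_\eps*f_j)(Z_j)\ge S/2$ for large $j$. As $f_j\le1/|Y|$, these points stay at a bounded distance from the $x$-axis. After translations they are bounded. A subsequence of $\omega_j$ then converges weakly-$*$ to some $\omega$ with $M:=I(\omega)\in(0,1]$.

Split $\omega_j$ into its parts in $B_\rho$, in $B_{2\rho}\setminus B_\rho$ and outside $B_{2\rho}$. Let first $j\to\infty$ and then $\rho\to\infty$. The energy of the first part tends to $E(\omega)$. The impulse of the second part tends to zero, and so does its contribution to the energy, because the $U_{\omega_j}$ are uniformly bounded. The impulse of the third part tends to $1-M$. Its interaction with the first part is $O(\rho^{-2})$, since $g\le y\eta/(\pi|z-\zeta|^2)$. Thus
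$$S\le E(\omega)+S(1-M)^{4/3}\le S\big(M^{4/3}+(1-M)^{4/3}\big).$$
It follows that $M=1$ and $E(\omega)=S$.

Let $0\le\tilde\omega\le1$ have finite impulse. Differentiating $E-SI^{4/3}$ along the segment from $\omega$ to $\tilde\omega$, we find
$$\int_\HH u\,(\tilde\omega-\omega)\le0,\qquad u=\psi_\omega-\frac23Sy.$$
So $\omega=1$ a.e.\ in $\{u>0\}$ and $\omega=0$ a.e.\ in $\{u<0\}$. On $\{u=0\}$ we have $\omega=-\Delta u=0$ a.e. The set $D=\{u>0\}$ is bounded because $U_\omega\to0$ at infinity. Hence $D$ is a patch and $\omega=\chi_D$. Finally,
$$\int_\HH y\,|\omega_j-\chi_D|=I(\omega_j)-1+2\int_Dy\,(1-\omega_j)\to0,$$
which proves the claim.

In particular a patch exists. Together with Lemma \ref{reduce} and Corollary \ref{unique}, this completes the proof of Theorem A. We have also shown that $S$ is attained and that every maximizer is the characteristic function of a patch. So Theorem B (i) follows from Theorem A.

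Suppose that Theorem B (ii) fails. Then there are $\eps>0$, numbers $\delta_j\to0$, corresponding solutions $\omega^j$ and times $t_j$ at which the infimum exceeds $\eps$. Since the potentials $U_\omega$ are uniformly bounded, $|E(\omega^j_0)-E(\chi_{D_*})|\le C\delta_j$. By Theorem \ref{yud}, the functions $\omega^j(t_j)/(1+\delta_j)$ satisfy (\ref{maxseq}) after the fixed dilation which makes the impulse of $D_*$ equal to one. By the claim and Theorem A, a subsequence converges after translations to $\chi_{D_*}$ in $L^1(\HH,y\,dz)$. This contradicts the choice of $t_j$.
\end{proof}

\end{document}
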